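\documentclass[12pt,letterpaper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem*{note}{Note}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\D}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}

\title[Singularities of locally constrained flows]{Finite-time singularities for the Guan--Li flow\\ and the Brendle--Guan--Li flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer in the negative two long-time existence questions for locally constrained curvature flows of hypersurfaces.Let $1\le k\le n-1$.
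For the Guan--Li flow, with speed $\phi'-uH_{k+1}/H_k$, we find smooth strictly convex initial data in $\Sp^{n+1}$, and in the other space forms, whose curvature blows up in finite time.
The solution stays smooth as a function of its normal, and the limit hypersurface is of class exactly $C^{1,1/3}$.
For the Brendle--Guan--Li flow, with speed $\phi'H_{k-1}/H_k-u$, we find a smooth, star-shaped, $k$-convex hypersurface of $\Hy^{n+1}$ from which no solution exists for all time, even among immersed ones.
In both results the range of $k$ is optimal.
\end{abstract}
\maketitle

\section{Introduction}

A geometric inequality can often be proved by deforming a hypersurface to a sphere while one side of the inequality stays fixed and the other is monotone.
In this way Guan and Li~\cite{GL09} derived the quermassintegral inequalities for star-shaped $k$-convex domains of $\R^{n+1}$ from the expanding flows of Gerhardt~\cite{Ge90} and Urbas~\cite{Ur90}.
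To carry the method to curved spaces they introduced, partly with Brendle, flows whose conservation law comes from the Minkowski identities and needs no nonlocal term.
The main difficulty of this program, surveyed in~\cite{GL21}, is long-time existence.

We recall the two flows.
Let $n\ge2$, and write the space form of curvature $K\in\{1,0,-1\}$ in polar coordinates about a point $o$ as $d\rho^2+\phi(\rho)^2g_{\Sp^n}$, where $\phi=\sin\rho$, $\rho$ or $\sinh\rho$.
When $K=1$ we work in the open hemisphere centered at $o$.
For a closed hypersurface with outward normal $\nu$, let $u=\langle\phi\,\partial_\rho,\nu\rangle$, and let $H_j$ be the normalized $j$-th mean curvature.
The \emph{Guan--Li flow} is
\begin{equation}\label{eq:GL}
  \partial_tX=\Big(\phi'-u\,\frac{H_{k+1}}{H_k}\Big)\nu,\qquad 0\le k\le n-1,
\end{equation}
and the \emph{Brendle--Guan--Li flow} is
\begin{equation}\label{eq:BGL}
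  \partial_tX=\Big(\phi'\,\frac{H_{k-1}}{H_k}-u\Big)\nu,\qquad 1\le k\le n.
\end{equation}
Each keeps the $k$-th quermassintegral constant and makes a neighboring one monotone.

For $k=0$, the flow \eqref{eq:GL} takes every star-shaped hypersurface to a sphere~\cite{GL15}.
For $k\ge1$ and strictly convex data in $\Sp^{n+1}$, Chen, Guan, Li and Scheuer~\cite{CGLS22} established all the required a priori estimates except an upper bound for the curvature, which they put forward as an open problem.
Our first theorem shows that there is no such bound.

\begin{theorem}\label{thm:A}
Let $1\le k\le n-1$ and $K\in\{1,0,-1\}$.
There is a smooth, closed, strictly convex hypersurface enclosing $o$ whose evolution $M_t$ by \eqref{eq:GL} has a finite maximal time $T$.
The $M_t$ are strictly convex, and the maximum of their principal curvatures is comparable to $(T-t)^{-1}$.
As $t\to T$ they converge to a convex hypersurface that is of class $C^{1,1/3}$, and of class $C^{1,\beta}$ for no $\beta>1/3$.
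The curvature also blows up in finite time for all initial data sufficiently $C^\infty$-close to $M_0$.
\end{theorem}

In $\R^{n+1}$, Guan and Li~\cite{GL18,GL21} obtained long-time existence and convergence by passing to the equation for the support function.
The support function in our example also remains smooth at time $T$.
What fails is the positivity of its radii of curvature, so a long-time solution of the scalar equation need not describe a family of smooth hypersurfaces.

Our second theorem concerns \eqref{eq:BGL} in hyperbolic space.
Brendle, Guan and Li~\cite{BGL} proved convergence to a geodesic sphere when $k=n$.
For the other values of $k$ they proved it for star-shaped $k$-convex data that satisfy an additional gradient bound.
Hu, Li and Wei~\cite{HLW22} proved convergence for horospherically convex data.
Scheuer and Xia~\cite{SX19} treated all star-shaped $k$-convex data after dividing the speed by $\phi'$, which destroys the conservation law.
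To our knowledge it has remained open whether \eqref{eq:BGL} itself converges for all star-shaped $k$-convex data, as it does in $\R^{n+1}$; see~\cite{GL21,HLW22}.

\begin{theorem}\label{thm:B}
Let $1\le k\le n-1$.
There is a smooth closed hypersurface in $\Hy^{n+1}$, with $u>0$ and $H_1,\dots,H_{n-1}>0$, whose evolution by \eqref{eq:BGL} has a finite maximal time.
This is so even if the evolving hypersurfaces are only required to be immersed.
\end{theorem}

By the results quoted above, neither theorem extends to the remaining value of $k$.
We also show in Remark~\ref{rk:convex} that \eqref{eq:BGL} can destroy star-shapedness when the initial hypersurface is strictly convex.

The method comes from Wu's singular solution of the special Lagrangian curvature equation~\cite{Wu26}; a related example was found independently by Qiu and Tao~\cite{QT26}.
Wu describes a hypersurface of revolution with the slope of its meridian as independent variable.
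The problem is regular in that variable, and the $C^{1,1/3}$ singularity appears only on returning to the base, through a map whose derivative has a double zero.
Smooth solutions with large curvature are then obtained by perturbing the degenerate one.
For flows, Andrews, McCoy and Zheng~\cite{AMZ13} had earlier used the support function to exhibit loss of smoothness under certain speeds that depend on the curvature alone.
In \eqref{eq:GL} the cause is instead the factor $u$.

To prove Theorem~\ref{thm:A} we write \eqref{eq:GL} as an equation on the sphere of normals.
For $k\ge1$ this equation remains strictly parabolic where one radius of curvature vanishes.
A computation on the rim of a flat disc shows that such a radius can have a negative time derivative.
We then arrange a double zero and pass to a nearby parallel hypersurface, which is smooth but reaches the singular profile after a short time.

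Theorem~\ref{thm:B} also rests on an object that is regular in its own parameters and projects badly, but now the projection fails to be injective globally.
The initial hypersurface is a thin fork with two long radial prongs, whose necks are obtained by prescribing the slope of a meridian.
Since $\phi'=\cosh\rho$ is large far from $o$, the prongs thicken near their tips and meet before the branching region has moved appreciably.
A family of parallel hypersurfaces, allowed to overlap itself, shows that they meet as different sheets.
On the other hand, we prove that a solution that exists for all time never overlaps itself.
Collision as an obstruction to expanding flows is familiar from the two-sphere example of Huisken and Ilmanen~\cite{HI01} and from work of Harvie~\cite{Ha22}, where the data are not star-shaped.
The necks are a variant of those of Gromov--Lawson~\cite{GrL80} and Lawson--Michelsohn~\cite{LM84}.

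Standard facts are gathered in Section~\ref{sec:prelim}.
The two theorems are proved in Sections~\ref{sec:A} and~\ref{sec:B}, which are independent of each other.

\subsection*{Notation}
Principal curvatures are signed so that small spheres with the outward normal have positive curvature.
We write $\mathbf 1=(1,\dots,1)\in\R^n$, and $B_\varrho(q)$ for an open Euclidean ball.

\section{Preliminaries}\label{sec:prelim}

\subsection{Curvature quotients}

For $1\le j\le n$ let
\[
  \Gamma_j=\{\kappa\in\R^n:H_1(\kappa)>0,\dots,H_j(\kappa)>0\},\qquad F_j=H_j/H_{j-1},
\]
where $H_0=1$ and $H_j(\mathbf 1)=1$.
The open cone $\Gamma_j$ is a component of $\{H_j\neq0\}$, and it is preserved by adding a vector with non-negative entries.
On $\Gamma_j$ the function $F_j$ is positive and homogeneous of degree one, and all its partial derivatives are positive.
Since
\begin{equation}\label{eq:Hj}
  H_j(c,1,\dots,1)=\frac{jc+n-j}{n},
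\end{equation}
the vector $(0,1,\dots,1)$ lies in $\Gamma_{n-1}$, and
\begin{equation}\label{eq:cyl}
  F_j(0,1,\dots,1)=\frac{n-j}{n-j+1}\qquad(j\le n-1).
\end{equation}
If all $\kappa_i$ are positive, then
\begin{equation}\label{eq:dual}
  F_{k+1}(\kappa)=1/F_{n-k}(\kappa_1^{-1},\dots,\kappa_n^{-1}).
\end{equation}

\subsection{Solutions and their dependence on the data}

\begin{definition}
A hypersurface is \textbf{$k$-convex} if its principal curvatures lie in $\Gamma_k$, and \textbf{star-shaped} if $u>0$.
A \textbf{solution} of \eqref{eq:GL} or \eqref{eq:BGL} is a smooth family of immersions with the prescribed normal speed, which are $(k+1)$-convex in the first case and $k$-convex in the second.
\end{definition}

We use the following standard result; see \cite[Chapter~8]{Lu95} and \cite[Section~7]{HP99}.

\begin{lemma}\label{lem:dep}
Consider an equation $\partial_th=\mathcal S(z,h,\D h,\D^2h;\ve)$ on a closed manifold.
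Suppose that $\mathcal S$ is smooth on an open set of its arguments, and that its derivative in $\D^2h$ is positive definite there.
Then smooth initial data whose $2$-jets lie in this set have a unique smooth solution for a short time.
If such a solution exists on $[0,t_1]$, so do the solutions with nearby $\ve$ and $C^\infty$-nearby initial data, and they depend continuously on both in the $C^\infty$ topology.
\end{lemma}

The lemma applies to both flows, once they are written for normal graphs.

\subsection{Parallel hypersurfaces}

Let a hypersurface of $\R^{n+1}$ have position vector $p$, normal $\nu$ and principal curvatures $\lambda_i$.
If $d$ is a constant with $1+d\lambda_i>0$ for all $i$, then $p+d\nu$ is an immersion with the same normal.
Its support function is $p\cdot\nu+d$, and its principal curvatures are
\begin{equation}\label{eq:parallel}
  \lambda^d_i=\frac{\lambda_i}{1+d\lambda_i}.
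\end{equation}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

In this section $m=n-k$, so that $1\le m\le n-1$.
We allow any $K\in\R$, with $\phi''=-K\phi$, $\phi(0)=0$ and $\phi'(0)=1$.
The speed in \eqref{eq:GL} is unchanged when all lengths are multiplied by a constant.
It therefore suffices to prove the theorem for $K=\iota\ve^2$, where $\iota\in\{1,0,-1\}$ is given and $\ve>0$ is as small as we wish.

\subsection{Reduction to an equation on the sphere of normals}

We use the projective model centered at $o$, in which geodesics are straight lines of $\R^{n+1}$.
Let $h(z)$, $z\in\Sp^n$, be the Euclidean support function of a strictly convex hypersurface enclosing the origin.
With $g$ the round metric, put
\[
  x=hz+\D h,\qquad A[h]=\D^2h+hg,
\]
\[
  P=\sqrt{1+K|x|^2},\qquad Q=\sqrt{1+Kh^2},\qquad \hat g=g+KQ^{-2}\,dh\otimes dh .
\]
The map $z\mapsto x$ parametrizes the hypersurface, and its differential is $A[h]$.

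\begin{lemma}\label{lem:scalar}
As long as $A[h]>0$, the flow \eqref{eq:GL} is equivalent to
\begin{equation}\label{eq:scalar}
  \partial_th=\mathcal S_K[h]:=Q-\frac{h\,P^2}{Q\,F_m(\hat g^{-1}A[h])}.
\end{equation}
\end{lemma}

\begin{proof}
For $K=0$ we have $u=h$, the normal speed is $\partial_th$, and the eigenvalues of $A[h]$ are the $\kappa_i^{-1}$.
The claim then follows from \eqref{eq:dual}.

For $K\ne0$, realize the space form in the quadric $\langle X,X\rangle=1/K$ of $\R^{n+1}\times\R$, with the product $\langle(x,x_0),(y,y_0)\rangle=x\cdot y+x_0y_0/K$.
The position and the unit normal are
\[
  X=(x,1)/P,\qquad \nu=(z,-Kh)/Q .
\]
Here $\phi'$ is the last coordinate of $X$, and its gradient is $-K\phi\,\partial_\rho$.
Hence
\[
  \phi'=1/P,\qquad u=h/Q,\qquad \langle\partial_tX,\nu\rangle=\partial_th/(PQ).
\]
The second and third fundamental forms are
\[
  \langle dX,d\nu\rangle=A[h]/(PQ),\qquad\langle d\nu,d\nu\rangle=\hat g/Q^2 .
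\]
Thus the $\kappa_i^{-1}$ are the eigenvalues of $(Q/P)\,\hat g^{-1}A[h]$.
Substituting into \eqref{eq:GL} and using \eqref{eq:dual} gives \eqref{eq:scalar}.
\end{proof}

Equation \eqref{eq:scalar} depends smoothly on $K$.
It is strictly parabolic whenever $h>0$ and the eigenvalues of $\hat g^{-1}A[h]$ lie in $\Gamma_m$.
Because $m\le n-1$, one eigenvalue may pass through zero without affecting this.

\subsection{The degenerate profile}

Write $z=(\omega\sin\theta,\cos\theta)$ with $\omega\in\Sp^{n-1}$ and $\theta\in[0,\pi]$.
Call $h$ \emph{symmetric} if it depends only on $\theta$ and is invariant under $\theta\mapsto\pi-\theta$.
For such $h$ we restrict attention to $[0,\pi/2]$.
The eigenvalues of $A[h]$ with respect to $g$ are
\[
  r_1[h]=h_{\theta\theta}+h,\qquad r_2[h]=h+h_\theta\cot\theta,
\]
the second with multiplicity $n-1$.
Since $r_1$ is a linear operator, a symmetric solution of \eqref{eq:scalar} satisfies
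\begin{equation}\label{eq:r1t}
  \partial_t\,r_1[h]=r_1\big[\mathcal S_K[h]\big].
\end{equation}
Set $\theta_0=\pi/6$.

\begin{lemma}\label{lem:profile}
There is a symmetric function $h_0\in C^\infty(\Sp^n)$ such that
\begin{enumerate}[\rm(i)]
\item $h_0>0$ and $r_2[h_0]>0$ everywhere;
\item $r_1[h_0]>0$ on $[0,\pi/2]\setminus\{\theta_0\}$, while $r_1[h_0]=0$ and $\partial_\theta^2r_1[h_0]>0$ at $\theta_0$;
\item $r_1[\mathcal S_0[h_0]]<0$ at $\theta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: a lens with a sharp rim.}
Let $\psi$ be the convolution of the absolute value function with an even mollifier that is supported in $(-1/4,1/4)$ and positive at $0$.
Then $\psi$ is positive, even and convex, $\psi''(0)>0$, and $\psi(y)=|y|$ for $|y|\ge1/4$.
Put
\[
  h_*=|\cos\theta|\,\psi(\tan\theta).
\]
Where $|\tan\theta|\ge1/4$, this equals $\sin\theta$, the support function of a flat disc.
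Hence $h_*$ is smooth, positive and symmetric on $\Sp^n$.
For $0<\theta<\pi/2$,
\[
  r_1[h_*]=\frac{\psi''(\tan\theta)}{\cos^3\theta}\ge0,\qquad r_2[h_*]=\frac{\psi'(\tan\theta)}{\sin\theta}>0 .
\]
At the two endpoints $r_2[h_*]$ equals $\psi''(0)$ and $1$, so it is positive everywhere.

Near $\theta_0$ we have $r_1[h_*]=0$ and $r_2[h_*]=1/\sin\theta$.
By \eqref{eq:cyl},
\[
  \mathcal S_0[h_*]=1-\gamma\sin^2\theta,\qquad \gamma=\frac{k+1}{k}>1 .
\]
Consequently
\begin{equation}\label{eq:sign}
  r_1\big[\mathcal S_0[h_*]\big](\theta_0)=1-2\gamma+3\gamma\sin^2\theta_0=1-\tfrac54\gamma<0 .
\end{equation}

{\it Step 2: a double zero.}
The function $h_1=3+\frac43\cos2\theta-\frac2{15}\cos4\theta$ is smooth and symmetric on $\Sp^n$, and
\[
  r_1[h_1]=(2\cos2\theta-1)^2 .
\]
Thus $h_0=h_*+\mu h_1$ satisfies (ii) for every $\mu>0$.
For small $\mu$, properties (i) and (iii) follow from Step 1 by continuity.
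\end{proof}

\subsection{Perturbation and regularity of the limit}

Let $h^\ve$ solve \eqref{eq:scalar} with $K=\iota\ve^2$ and
\[
  h^\ve(\cdot,0)=h_0+\ve .
\]
By Lemma~\ref{lem:profile}, the eigenvalues of $A[h_0]$ lie in $\Gamma_{n-1}\subset\Gamma_m$.
So Lemma~\ref{lem:dep} applies at $\ve=0$, and $h^\ve\to h^0$ in $C^\infty$ on a fixed time interval.
By uniqueness, the solutions are symmetric.
We abbreviate $r_i^\ve=r_i[h^\ve]$.

\begin{lemma}\label{lem:first}
For small $\ve>0$ there are $0<T<t_1$ and $\theta_*\in(0,\pi/2)$ such that $h^\ve$ is smooth on $\Sp^n\times[0,t_1]$, with $h^\ve>0$ and $r_2^\ve>0$, and
\begin{enumerate}[\rm(i)]
\item for $t<T$, the minimum of $r_1^\ve(\cdot,t)$ is positive and comparable to $T-t$;
\item $r_1^\ve(\cdot,T)$ is comparable to $(\theta-\theta_*)^2$ on $[0,\pi/2]$;
\item $r_1^\ve(\theta_0,t_1)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:profile} and \eqref{eq:r1t}, there are a compact interval $J\subset(0,\pi/2)$ centered at $\theta_0$ and a time $t_1>0$ with the following properties.
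For $\ve=0$ and $0\le t\le t_1$, we have $h^\ve>0$ and $r_2^\ve>0$ everywhere, and
\[
  \partial_tr_1^\ve<0<\partial_\theta^2r_1^\ve\ \text{ on }J,\qquad
  r_1^\ve>0\ \text{ on }[0,\pi/2]\setminus\operatorname{int}J .
\]
In particular $r_1^0(\theta_0,t_1)<0$.
These are strict inequalities on compact sets, so they persist for small $\ve>0$.
This proves (iii).

Initially $r_1^\ve\ge\ve$.
Hence $r_1^\ve$ first vanishes at some time $T\in(0,t_1)$, at a point $\theta_*\in\operatorname{int}J$.
On $J\times[0,t_1]$, both $-\partial_tr_1^\ve$ and $\partial^2_\theta r_1^\ve$ lie between positive constants.
The first of these facts gives (i), and the second gives (ii).
\end{proof}

Fix such an $\ve$, and let $M_t$ be the image of $z\mapsto h^\ve z+\D h^\ve$ for $0\le t\le T$.
By Lemmas~\ref{lem:scalar} and~\ref{lem:first}(i), the $M_t$ with $t<T$ form a smooth strictly convex solution of \eqref{eq:GL} enclosing $o$.
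Their largest curvature is comparable to $(T-t)^{-1}$, so $T$ is the maximal time.
The parametrizations converge smoothly as $t\to T$.

\begin{lemma}\label{lem:reg}
The convex hypersurface $M_T$ is of class $C^{1,1/3}$, and not of class $C^{1,\beta}$ for any $\beta>1/3$.
\end{lemma}

\begin{proof}
It is smooth away from the parallels $\theta=\theta_*$ and $\theta=\pi-\theta_*$, and by symmetry we need only consider the first.
With $h=h^\ve(\cdot,T)$ and $r_i=r_i[h]$, the meridian is
\[
  R=h\sin\theta+h_\theta\cos\theta=r_2\sin\theta>0,\qquad Z=h\cos\theta-h_\theta\sin\theta .
\]
It satisfies $R_\theta=r_1\cos\theta$ and $Z_\theta=-r_1\sin\theta$.
By Lemma~\ref{lem:first}(ii), for $\theta_1<\theta_2$ near $\theta_*$,
\[
  R(\theta_2)-R(\theta_1)\ge c\int_{\theta_1}^{\theta_2}(\theta-\theta_*)^2\,d\theta\ge\frac c{12}(\theta_2-\theta_1)^3 .
\]
So $R$ has an inverse $\theta(R)$ of class $C^{0,1/3}$.
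By Cauchy's mean value theorem, $Z$ is a $C^1$ function of $R$, with $dZ/dR=-\tan\theta(R)$.
It is therefore of class $C^{1,1/3}$.

The same lemma gives $|R(\theta)-R(\theta_*)|\le C|\theta-\theta_*|^3$.
Hence $dZ/dR$ differs from its value at $R(\theta_*)$ by at least $c|R-R(\theta_*)|^{1/3}$, which excludes every larger exponent.
\end{proof}

Finally, take any initial hypersurface that is $C^\infty$-close to $M_0$, symmetric or not.
By Lemma~\ref{lem:dep}, its support function evolves smoothly by \eqref{eq:scalar} on $[0,t_1]$.
The tensor $A[h]$ is positive at $t=0$, and it has a negative eigenvalue at $t=t_1$ by Lemma~\ref{lem:first}(iii).
The curvature blows up when $A[h]$ first degenerates.
This proves Theorem~\ref{thm:A}.

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

Fix $1\le k\le n-1$ and write $F=F_k$.
We identify $\Hy^{n+1}$ with the Poincar\'e ball centered at $o$.
Until Remark~\ref{rk:convex}, $\nu$ denotes the Euclidean unit normal, and $\lambda$ the vector of Euclidean principal curvatures.

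\subsection{Reduction to an expanding flow}

\begin{lemma}\label{lem:expand}
A family $M_t$ solves \eqref{eq:BGL} if and only if the dilated family $e^tM_t$ has, at each of its points $p$, the Euclidean normal speed
\begin{equation}\label{eq:w}
  w=\frac{e^{2t}+|p|^2}{F\big((e^{2t}-|p|^2)\lambda+2(p\cdot\nu)\mathbf 1\big)} .
\end{equation}
The argument of $F$ is $2e^t$ times the vector of hyperbolic principal curvatures of $M_t$.
\end{lemma}

\begin{proof}
The hyperbolic metric is $4(1-|x|^2)^{-2}|dx|^2$.
In these coordinates
\[
  \phi\,\partial_\rho=x,\qquad \phi'=\frac{1+|x|^2}{1-|x|^2},\qquad
  \kappa=\frac{1-|x|^2}{2}\lambda+(x\cdot\nu)\mathbf 1 .
\]
So \eqref{eq:BGL} prescribes the Euclidean normal speed $(1+|x|^2)/(2F(\kappa))-x\cdot\nu$.
The substitution $p=e^tx$ cancels the last term and gives \eqref{eq:w}.
\end{proof}

Call a hypersurface \emph{admissible at time $t$} at a point $p$ if $|p|<e^t$ and the argument of $F$ in \eqref{eq:w} lies in $\Gamma_k$.
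Then $w$ is defined and positive.
The monotonicity of $F$ gives the following \emph{touching principle}.
Suppose that two admissible hypersurfaces are tangent at $p$ with the same normal, and that the first lies locally on the inner side of the second.
Then at $p$ the value of $w$ for the first is at most its value for the second.

\subsection{Solutions that exist for all time}

In this subsection, $M_0$ is star-shaped and $k$-convex, and it bounds the open set $\Om_0\subset B_1(0)$.
We assume that its evolution exists for all $t\ge0$.
After dilating and reparametrizing, we obtain a smooth map
\[
  Y:M_0\times[0,\infty)\to\R^{n+1},\qquad Y(p,0)=p,\qquad\partial_tY=w\nu .
\]
It is a local diffeomorphism, because $w>0$.

\begin{lemma}\label{lem:embedded}
The map $Y$ is a diffeomorphism onto $\R^{n+1}\setminus\Om_0$.
Define $\tau$ on $\R^{n+1}$ by $\tau(Y(p,t))=t$, and $\tau=0$ on $\Om_0$.
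If $\overline B_{\varrho_0}(q)\subset\Om_0$, then $\tau\le t$ on $\overline B_{\varrho(t)}(q)$, where
\begin{equation}\label{eq:rho}
  \varrho(t)=\varrho_0\Big(\frac{e^{2t}-|q|^2}{1-|q|^2}\Big)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: the swept region.}
Glue $M_0\times[0,\infty)$ to $\overline\Om_0$ along $M_0$.
This gives a connected manifold $\mathcal N$ and a local homeomorphism $\Pi:\mathcal N\to\R^{n+1}$, equal to $Y$ on the first piece and to the identity on the second.
Give $\mathcal N$ the flat structure pulled back by $\Pi$.
For now, regard $\tau$ as a function on $\mathcal N$.
Its sublevel sets are compact, and $\D\tau=\nu/w$ where $\tau>0$.

Let $d(t)$ be the distance in $\mathcal N$ from $q$ to $\{\tau=t\}$ for $t>0$, and to $M_0$ for $t=0$.
This is a continuous function.
Geodesics from $q$ exist up to length $d(t)$.
They define a continuous right inverse $E$ of $\Pi$ on $\overline B_{d(t)}(q)$, with $\tau\circ E\le t$.

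{\it Step 2: $d(t)>\varrho(t)$ for all $t$.}
Put $D=e^{2t}-|q|^2$.
Since $\varrho_0^2<1-|q|^2$, we have $\varrho^2<D$ for all $t$.
On the sphere $\partial B_\varrho(q)$, the argument of $F$ in \eqref{eq:w} is $\varrho^{-1}(D+\varrho^2)\mathbf 1$.
The value of $w$ on this sphere is therefore
\begin{equation}\label{eq:sphere}
  \frac{\varrho\,(e^{2t}+|p|^2)}{D+\varrho^2}>\frac{\varrho\,e^{2t}}{2D}=\frac{d\varrho}{dt}.
\end{equation}

Suppose that $t_1>0$ is the first time at which $d=\varrho$.
Then $\tau\circ E=t_1$ at some point $p=q+\varrho(t_1)\omega$ with $|\omega|=1$, while $\tau\circ E\le t$ on $\overline B_{\varrho(t)}(q)$ for all $t\le t_1$.
So at $p$ the gradient of $\tau\circ E$ is parallel to $\omega$.
Differentiating along $t\mapsto q+\varrho(t)\omega$ gives
\[
  \frac{d\varrho}{dt}\,\frac{\omega\cdot\nu}{w}\ge1 .
\]
Thus $\nu=\omega$, and the solution has speed $w\le d\varrho/dt$ at $p$.
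But the sphere touches the solution there from the inner side.
This contradicts \eqref{eq:sphere} and the touching principle.

{\it Step 3: injectivity.}
By Step 2, $d(t)\to\infty$, so $E$ is defined on all of $\R^{n+1}$.
Its image is open, since $\Pi$ is a local homeomorphism.
The image is also closed, being the fixed point set of $E\circ\Pi$.
Hence it is all of $\mathcal N$, and $\Pi$ is bijective.
Both assertions follow.
\end{proof}

\begin{definition}\label{def:barrier}
A \textbf{barrier} is a smooth map $\Phi:M_0\times[0,T]\to\R^{n+1}$ with $\Phi(p,0)=p$, such that each $\Phi(\cdot,t)$ is an immersion, is admissible at time $t$, and has normal speed strictly larger than its own value of $w$.
\end{definition}

A barrier is a local diffeomorphism, but it need not be injective.
The comparison principle then takes the form of a lifting property.

\begin{lemma}\label{lem:lift}
If $\Phi$ is a barrier, there is a continuous map
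\[
  \zeta:\{\tau<T\}\setminus\Om_0\to M_0\times[0,T]
\]
such that $\Phi\circ\zeta$ is the identity and $\zeta(p)=(p,0)$ on $M_0$.
\end{lemma}

\begin{proof}
We look for a lift $\hat Y=(\xi,\vartheta)$ of $Y$, with values in $M_0\times[0,T]$, such that
\[
  \Phi\circ\hat Y=Y,\qquad\hat Y(p,0)=(p,0),\qquad 0<\vartheta(p,t)<t\ \text{ for }t>0 .
\]
For small times, $\Phi$ and $Y$ both parametrize an outer collar of $M_0$.
At $t=0$ the derivative $\partial_t\vartheta$ is the ratio of their normal speeds, which lies in $(0,1)$.
So the lift exists on a maximal interval $[0,t_1)$ with $0<t_1\le T$.

Suppose that $t_1<T$.
In the metric pulled back by $\Phi$, the curves $\hat Y(p,\cdot)$ have uniformly bounded speed, and $M_0\times[0,T]$ is compact.
Hence $\hat Y$ extends continuously to $t=t_1$.
There $\vartheta\le t_1<T$.
Also $\vartheta>0$, because $Y(\cdot,t_1)$ misses $M_0$ by Lemma~\ref{lem:embedded}.
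The lift therefore extends smoothly beyond $t_1$, and maximality forces $\vartheta(p,t_1)=t_1$ for some $p$.

At this point $Y(\cdot,t_1)$ touches $\Phi(\cdot,t_1)$ from the inner side, and $\partial_t\vartheta\ge1$.
The last inequality says that the two normals agree and that $Y$ moves at least as fast as $\Phi$.
This contradicts the touching principle and Definition~\ref{def:barrier}.
So $t_1=T$, and we take $\zeta=\hat Y\circ Y^{-1}$.
\end{proof}

\subsection{The fork}

Use coordinates $(y,\sigma)\in\R^n\times\R$.
Fix a smooth convex region of revolution $\mathcal C\subset\{\sigma\le0\}$ that coincides with the cylinder $\{|y|\le1\}$ for $\sigma\le-2$, and whose boundary over $\{|y|\le1/2\}$ is the paraboloid $\sigma=-|y|^2/2$.
The principal curvatures of $\partial\mathcal C$ are non-negative, and $n-1$ of them are bounded below by a positive constant.
Set $a=1/4$.

\begin{lemma}\label{lem:fork}
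There are $b\in(0,a)$, $L>0$ and a region $\mathcal F\subset\R^n\times\R$ with smooth connected boundary such that
\begin{enumerate}[\rm(i)]
\item $\mathcal F$ is the cylinder $\{|y|\le1\}$ for $\sigma\le-L$, and the union of the two cylinders $\{|y\mp ae_1|\le b\}$ for $\sigma\ge L$;
\item the outward normal of $\partial\mathcal F$ has non-negative $\sigma$-component;
\item the principal curvatures of $\partial\mathcal F$ lie in a compact subset of $\Gamma_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: a neck on the paraboloid.}
Consider a hypersurface of revolution about the $\sigma$-axis.
Let $r=|y|$, and let $\theta$ be the angle between the normal and the axis.
Parametrize the meridian by arclength $\ell$, in the direction of the axis, so that $r_\ell=-\cos\theta$ and $\sigma_\ell=\sin\theta$.
The principal curvatures are
\[
  \lambda_{\rm mer}=-\theta_\ell=\frac{d(\sin\theta)}{dr},\qquad\lambda_{\rm par}=\frac{\sin\theta}{r},
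\]
the second with multiplicity $n-1$.
Put $\alpha=1/(8n)$.
The inequality $\lambda_{\rm mer}\ge-\alpha\lambda_{\rm par}$ says that $r^\alpha\sin\theta$ is non-decreasing in $r$.

On the paraboloid, $\sin\theta=r/\sqrt{1+r^2}$.
Choose a smooth, positive, non-decreasing function $\eta$ on $(0,1/8]$ that equals $r^{1+\alpha}/\sqrt{1+r^2}$ near $1/8$ and is constant on $(0,1/16]$.
Starting at $r=1/8$, continue the meridian of the paraboloid inward by prescribing
\[
  \sin\theta=r^{-\alpha}\eta(r).
\]
The right side is less than $1$ on $[1/16,1/8]$.
For smaller $r$ it equals $(r_*/r)^\alpha$, with some $r_*\in(0,1/16)$.
There the meridian solves the regular system
\[
  r_\ell=-\cos\theta,\qquad\theta_\ell=\alpha\sin\theta/r,
\]
so it crosses $\theta=\pi/2$ at $r=r_*$ after a finite length.

Now replace $\theta(\ell)$ by $G(\theta(\ell))$, where $G$ is the convolution of $\min\{\theta,\pi/2\}$ with an even mollifier of small support, and integrate the meridian again.
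We have $0\le G'\le1$, and on the short transition interval $r$ and $\sin\theta$ change arbitrarily little.
The new meridian therefore satisfies
\begin{equation}\label{eq:neck}
  0<\theta\le\pi/2,\qquad \lambda_{\rm par}>0,\qquad\lambda_{\rm mer}\ge-2\alpha\lambda_{\rm par},
\end{equation}
and it continues smoothly as a vertical half-line $r=b$, with $0<b<1/8$.

{\it Step 2: two necks.}
The affine maps
\[
  (y,\sigma)\mapsto\big(y\pm ae_1,\ \sigma\mp ay_1-a^2/2\big)
\]
preserve the paraboloid and the vertical direction.
Use them to transplant the neck into $\partial\mathcal C$ over the two disjoint discs $\{|y\mp ae_1|\le1/8\}$.
The resulting region $\mathcal F$ satisfies (i) and (ii).

At each point, these maps multiply the second fundamental form by a positive number, and they distort the first fundamental form by a factor between $1/2$ and $2$.
By \eqref{eq:neck} and the min--max principle, the ordered principal curvatures $\lambda_1\le\dots\le\lambda_n$ of the transplanted necks satisfy
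\[
  \lambda_2>0,\qquad\lambda_1\ge-8\alpha\lambda_2=-\lambda_2/n .
\]
By \eqref{eq:Hj}, $(-1/n,1,\dots,1)\in\Gamma_{n-1}$, and so $\lambda\in\Gamma_{n-1}$.
The same holds on the remaining part of $\partial\mathcal C$.
Compactness in (iii) follows from (i).
\end{proof}

\subsection{The initial hypersurface and its barrier}

Write points of $\R^{n+1}$ as $p=(p',s)$.
Let $s_1\in(1/2,1)$, to be fixed below, and let $\delta>0$ be small.
Take the region $\delta\mathcal F+(0,1/2)$.
Close its trunk at height $s=-1/4$ with a translate of $-\delta\mathcal C$, and close its two prongs at height $s=s_1$ with translates of $b\delta\mathcal C$.
Call the resulting closed connected hypersurface $\Sigma$.

Next we make the prongs radial.
Let $\chi$ be a smooth convex function that equals $1/4$ for $s\le1/16$ and $2s$ for $s\ge1/4$.
Then $\chi\ge 1/4$ and $\chi-s\chi'\ge0$.
Put
\[
  \Psi(p',s)=(\chi(s)p',s),\qquad M=\Psi(\Sigma).
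\]
The pullback of the position field by $\Psi$ is $\big((1-s\chi'/\chi)p',s\big)$.
For $s\ge1/4$ it is vertical and points upward, so by Lemma~\ref{lem:fork}(ii) it never points into the region bounded by $\Sigma$.
The same is clear on the trunk and its cap.
Therefore
\begin{equation}\label{eq:weakstar}
  p\cdot\nu\ge0\quad\text{on }M .
\end{equation}

We describe $M$ at scale $\delta$.
Let $\delta\to0$, and let points of $M$ converge to $(0,s)$.
There $D\Psi=\operatorname{diag}(\chi(s)I,1)$, which is the identity when $s=1/2$.
Dilate $M$ by $1/\delta$ about the chosen points.
Along a subsequence, it converges smoothly near them to a translate of one of the following \emph{models}:
\begin{enumerate}[\rm(a)]
\item $\partial\mathcal F$, which is needed only if $s=1/2$;
\item the image of $-\partial\mathcal C$ or of $b\,\partial\mathcal C$ under $\operatorname{diag}(cI,1)$, with $1/4\le c\le2$.
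\end{enumerate}
Here the convergence is local, and a limiting cylinder is regarded as a piece of a model of type (b).

\begin{lemma}[Choice of constants]\label{lem:const}
There are $c_0\in(0,a-b)$ and $c_1>0$, independent of $s_1$, with the following property.
Let $\lambda$ be the curvature vector at a point of a model.
Let $c_0\le d\le2c_0$ in case {\rm(a)}, and $d\ge c_0$ in case {\rm(b)}.
Then
\[
  1+d\lambda_i>0,\qquad\lambda^d\in\Gamma_{n-1},\qquad d\,F(\lambda^d)\ge c_1 .
\]
\end{lemma}

\begin{proof}
In case (a) this follows from \eqref{eq:parallel} and Lemma~\ref{lem:fork}(iii), once $c_0$ is small.
In case (b) all $\lambda_i$ are non-negative, and $n-1$ of them exceed a fixed $c_2>0$.
The corresponding entries of $d\lambda^d$ are at least $c_0c_2/(1+c_0c_2)$.
Now use \eqref{eq:cyl} and the monotonicity of $F$.
\end{proof}

We fix the remaining constants in the following order.
First define
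\[
  \Lambda(s)=\frac{3}{c_1(1-s^2)},\qquad T=\frac{\log2}{\Lambda(1/2)} .
\]
Then choose $1/2<s_0<s_1<1$, with $s_0$ so close to $1$ that
\begin{equation}\label{eq:s0}
  b\,\Big(\frac{e^{T}-s_0^2}{1-s_0^2}\Big)^{1/4}>2a .
\end{equation}
Only $\delta$ is still free.
Define
\begin{equation}\label{eq:Phi}
  \Phi(p,t)=p+c_0\delta\,e^{t\Lambda(s)}\nu(p),\qquad p=(p',s)\in M,\quad0\le t\le T,
\end{equation}
and let $M_0=\Phi(M,0)$.

\begin{lemma}\label{lem:barrier}
For small $\delta$, the map $\Phi(\cdot,0)$ is an embedding, and $M_0$ is a star-shaped, $(n-1)$-convex hypersurface of $\Hy^{n+1}$.
If $M$ is identified with $M_0$ by this map, then $\Phi$ is a barrier.
\end{lemma}

\begin{proof}
We claim that, for small $\delta$, the following hold at every point of $M\times[0,T]$.
The map $\Phi(\cdot,t)$ is an immersion into $B_1(0)$, the argument of $F$ in \eqref{eq:w} lies in $\Gamma_{n-1}$, and the normal speed exceeds $w$.

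If not, one of these fails along a sequence with $\delta\to0$.
We may assume that the points converge to $(0,s)$, that the times converge to $t$, and that the dilations of $M$ converge to a model.
Let $\lambda$ be the curvature vector of the model at the limit point, and put $d=c_0e^{t\Lambda(s)}$.
In case (a) we have $d\le2c_0$ by the choice of $T$, so Lemma~\ref{lem:const} applies in both cases.

The function $\Lambda$ is smooth on $[-1/4,s_1]$ and independent of $\delta$.
After dilation, the displacement in \eqref{eq:Phi} therefore converges smoothly to the constant $d$.
So the dilated maps converge to the parallel hypersurface of the model at distance $d$, which is immersed.
The argument of $F$, multiplied by $\delta$, tends to $(e^{2t}-s^2)\lambda^d\in\Gamma_{n-1}$.
The normal speed of $\Phi$, divided by $\delta$, tends to $\Lambda(s)d$.
On the other hand,
\[
  \frac w\delta\longrightarrow\frac{e^{2t}+s^2}{(e^{2t}-s^2)F(\lambda^d)}\le\frac{2d}{c_1(1-s^2)}<\Lambda(s)\,d .
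\]
Since also $|s|\le s_1<1$, all the conditions hold far along the sequence.
This contradiction proves the claim.

Finally, $\Phi(\cdot,0)$ is the parallel hypersurface of $M$ at distance $c_0\delta$.
By \eqref{eq:weakstar}, its support function is positive.
Its radial projection to $\Sp^n$ is thus a covering, and hence a diffeomorphism, because $n\ge2$ and $M$ is connected.
So $M_0$ is embedded and has $u>0$.
It is $(n-1)$-convex by the claim at $t=0$ and Lemma~\ref{lem:expand}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Om_0$ be the region enclosed by $M_0$.
Let $I$ be the segment joining the two points
\[
  q_\pm=(\pm2s_0a\delta e_1,\ s_0).
\]
After dilation by $1/\delta$ about $(0,s_0)$, the hypersurface $M_0$ converges to two cylinders of radius $2s_0b+c_0$, with axes through $\pm2s_0ae_1$.
These are disjoint, since $c_0<a-b$ and $2s_0>1$.
So for small $\delta$ we have $\overline B_{b\delta}(q_\pm)\subset\Om_0$.
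Moreover, $I'=I\setminus\Om_0$ is a segment whose endpoints lie on different prongs of $M_0$.

Suppose that the evolution of $M_0$ exists for all time.
Apply Lemma~\ref{lem:embedded} to the balls $\overline B_{b\delta}(q_\pm)$ at time $T/2$.
By \eqref{eq:rho} and \eqref{eq:s0}, their radii then exceed $2a\delta$, so together they cover $I$.
Hence $\tau\le T/2$ on $I$.

By Lemmas~\ref{lem:lift} and~\ref{lem:barrier}, the segment $I'$ lifts through $\Phi$.
The $M$-component of the lift is a path in $M$ from one prong to the other.
By \eqref{eq:Phi}, $|\Phi(p,t)-p|\le C\delta$ with $C$ independent of $\delta$.
The path therefore stays in $\{|s-s_0|\le C\delta\}$.
For small $\delta$ this is impossible, because the two prongs are different components of $M\cap\{s>1/2+L\delta\}$.
Thus the maximal time is finite.
\end{proof}

\begin{remark}\label{rk:convex}
The perturbation argument of Section~\ref{sec:A} also shows that, for $1\le k\le n-1$, the flow \eqref{eq:BGL} can destroy the star-shapedness of strictly convex data in $\Hy^{n+1}$.
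Take a geodesic at distance $R>0$ from an axis and coplanar with it.
Parametrize it by arclength $s$ from the point nearest to the axis, and let $o$ be that point.
Rotate the segment $|s|\le2$ about the axis.
In the Klein model centered at the foot of the common perpendicular, this gives a piece of a round cylinder.
Close it up with smooth convex caps of revolution that are strictly convex at the poles.
The result is weakly convex and $(n-1)$-convex.

Along the segment we have $u=0$, and the principal curvatures are $0$ and, $n-1$ times, $\coth R/\cosh s$.
The speed in \eqref{eq:BGL} is therefore $S=C\cosh^2s$ there, with $C>0$.
At $t=0$ it follows that
\[
  \partial_tu=\phi'S-\langle\phi\,\partial_\rho,\D S\rangle=C\cosh s\,(1-\sinh^2s),
\]
which is negative at $s=1$.
So $u$ takes a negative value at some small time.
By Lemma~\ref{lem:dep}, the same happens for the nearby outer parallel hypersurfaces, which are strictly convex and enclose $o$.
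\end{remark}

\begin{note}
Our results concern the two flows.
They give no counterexample to the quermassintegral inequalities that motivated them, which can be approached by other deformations.
We do not know whether \eqref{eq:BGL} in $\Hy^{n+1}$ can have a finite maximal time when the initial hypersurface is convex.
\end{note}

\end{document}
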